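\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\bM}{\mathbf M}

\title{Cartier sections of optimal order on Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Z$ be a Fano type contraction with $\dim X=d$ and $\dim Z>0$, and let $(X,B)$ be $\epsilon$-lc with $-(K_X+B)$ nef over $Z$. Through any closed point $z\in Z$ we find a Cartier divisor $H$ such that $(X,B+tf^*H)$ is lc over $z$ for $t=c\,\epsilon^{2^{d-1}}$, where $c>0$ depends only on $d$ and the multiplicity of $Z$ at $z$. The exponent is optimal for all $d$ and $\dim Z$. The constant is explicit when $X=Z$, and it does not depend on the multiplicity when $\dim Z\leq 2$. For surface germs we obtain $t=\epsilon^2/6$, where the constant $1/6$ is optimal.
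\end{abstract}

\maketitle

\section{Introduction}

Throughout, the ground field is $\C$ and varieties are quasi-projective.

Birkar \cite{Bi19} proved that Fano type fibrations have lc complements of bounded index. Shokurov predicted that on an $\epsilon$-lc fibration the complement can be taken to be klt. Chen \cite[Theorem 1.6]{Ch24} showed that this prediction is equivalent to the following statement on lc thresholds.

\begin{conj}[Birkar--Shokurov]\label{conj}
For each natural number $d$ and each $\epsilon>0$ there is $t>0$ with the following property. Let $f:X\to Z$ be a contraction with $\dim X=d$ and $\dim Z>0$ such that $X$ is of Fano type over $Z$. Let $(X,B)$ be $\epsilon$-lc with $-(K_X+B)$ nef over $Z$. Then every closed point $z\in Z$ lies on an effective Cartier divisor $H$, defined near $z$, such that $(X,B+tf^*H)$ is lc over $z$.
\end{conj}

This conjecture has recently been proved. The present paper is about the size of $t$.

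\begin{rem}\label{rem:known}
(1) The case $\dim Z=1$ is due to Birkar \cite{Bi23}. In relative dimension one, Chen \cite{Ch22} found the optimal order $\epsilon^2$.

(2) The case $\dim Z=2$ is due to Chen \cite{Ch24}. For surface germs he obtained $t=\epsilon^2/24$ and showed that the order $\epsilon^2$ is optimal.

(3) Weighted blow-ups were treated by Sankaran and Santos \cite{SS21}, and toric pairs by Ambro \cite{Am22} and Chen \cite{Ch24}. Ambro \cite{Am25} gave an effective bound for toric pairs.

(4) The general case is proved in two preprints of OpenAI \cite{OA26a,OA26b}. Both argue by contradiction along a sequence, and the resulting $t$ is not effective.

(5) For the related problem of bounding the volumes of $\epsilon$-lc Fano varieties, the optimal order in $\epsilon$ was determined by Bie, Du and Yu \cite{BDY26}.
\end{rem}

\noindent\textbf{The optimal order.} Our main result gives the order of $t$ in all dimensions. We write $\mld(X/Z\ni z,B)$ for the infimum of the log discrepancies of the prime divisors over $X$ that are mapped to $z$. It is at least $\epsilon$ if $(X,B)$ is $\epsilon$-lc.

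\begin{thm}\label{thm:main}
For each natural number $d$ there is $c_d>0$ with the following property. Let $(X,B)$ be a pair of dimension $d$, let $f:X\to Z$ be a contraction with $n=\dim Z>0$, and let $z\in Z$ be a closed point of multiplicity $e$. Suppose that
\begin{itemize}
\item $\mld(X/Z\ni z,B)\geq\epsilon$, where $0<\epsilon\leq 1$,
\item $X$ is of Fano type over $Z$, and
\item $-(K_X+B)$ is nef over $Z$.
\end{itemize}
Then $z$ lies on an effective Cartier divisor $H$ such that $(X,B+tf^*H)$ is lc over $z$ for
$$t=c_d\,e^{-2^n}\,\epsilon^{2^{d-1}}.$$
If $n\leq 2$, one can take $t=c_d\,\epsilon^{2^{d-1}}$.
\end{thm}

The exponent $2^{d-1}$ cannot be lowered for any $1\leq n\leq d$, even if $Z$ is smooth. This is shown by a variant of the classical examples built from Sylvester's sequence (cf.\ \cite[\S 8]{Ko97}).

\begin{exa}\label{exa}
Fix an integer $q\geq 2$, and put $u_1=q$ and $u_{i+1}=u_i(u_i+1)$. Let $b_i=u_i+1$ for $i<d$ and $b_d=u_d-1$. Since $1/b_i=1/u_i-1/u_{i+1}$ for $i<d$, we have
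$$\sum_{i=1}^d\frac1{b_i}=\frac1q+\frac1{u_db_d}.$$
Let $r=d-n$ and $U=b_1\cdots b_r=u_{r+1}/q$. The numbers $b_1,\dots,b_r$ are pairwise coprime. Let $Z=\A^n$ with coordinates $y_{r+1},\dots,y_d$ and origin $z$, and let
$$X=\PP(1,U/b_1,\dots,U/b_r)\times Z,$$
with coordinates $y_0,\dots,y_r$ on the first factor. Put
$$B=\Big(1-\frac1q\Big)(y_0=0)+\frac1q\Big(\sum_{1\leq i\leq r}y_i^{b_i}+y_0^U\sum_{i>r}y_i^{b_i}=0\Big).$$
The weights add up to $1+(U-1)/q$, so $q(K_X+B)\sim 0$. Near $y_0=0$ the pair is a quotient of a log smooth klt pair. On the chart $y_0=1$ it is klt, because the lc threshold of $\sum y_i^{b_i}$ is $\min\{1,\sum 1/b_i\}>1/q$. Its log discrepancies lie in $\frac1q\Z$, so it is $\epsilon$-lc for $\epsilon=1/q$.

The monomial valuation with weights $1/b_i$ on this chart has log discrepancy $1/(u_db_d)$, and its value on the ideal of $z$ is $1/b_d$. Hence, for every $H$ through $z$, the lc threshold of $f^*H$ is at most $1/u_d\leq\epsilon^{2^{d-1}}$.
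\end{exa}

\noindent\textbf{The case of germs.} When $X=Z$ the constant is explicit. The proof uses neither complements nor the boundedness of Fano varieties.

\begin{thm}\label{thm:germ}
Let $(Z,\Delta)$ be a pair of dimension $n$ and let $z\in Z$ be a closed point of multiplicity $e$. Suppose that $Z$ carries some klt boundary near $z$ and that $\mld(Z\ni z,\Delta)\geq\epsilon$, where $0<\epsilon\leq1$. Then $z$ lies on an effective Cartier divisor $H$ such that $(Z,\Delta+tH)$ is lc near $z$ for
$$t=\Big(\frac{\epsilon}{6n^2e^2}\Big)^{2^{n-1}}.$$
\end{thm}

\noindent\textbf{The surface case.} In dimension two we replace the constant $1/24$ of \cite[Theorem 1.7]{Ch24} by the best possible one.

\begin{thm}\label{thm:surface}
Let $z$ be a closed point of a two-dimensional pair $(Z,\Delta)$ with $\mld(Z\ni z,\Delta)\geq\epsilon$, where $0<\epsilon\leq1$. Then $z$ lies on an effective Cartier divisor $H$ such that $(Z,\Delta+\frac{\epsilon^2}{6}H)$ is lc near $z$. The constant $1/6$ is attained by the $E_8$ singularity with $\Delta=0$ and $\epsilon=1$.
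\end{thm}

\begin{rem}
The complete statement one would like is Theorem \ref{thm:main} with $t=c_d\,\epsilon^{2^{d-1}}$ for every base. We obtain it when $\dim Z\leq2$, and whenever $e$ is bounded in terms of $d$. The latter holds if $Z$ is smooth or a hypersurface at $z$, since then $e\leq n$. For arbitrary bases of dimension at least three we neither prove nor disprove it. The multiplicity of such $\epsilon$-lc germs is unbounded, so Theorem \ref{thm:main} does not recover the uniformity in $Z$ proved in \cite{OA26a,OA26b}. We do not use those preprints.
\end{rem}

\noindent\textbf{The method.} We pass from $\C(X)$ to the field generated by a local equation of $H$ through a chain of subfields, lowering the transcendence degree by one at a time. Each step squares the lower bound on log discrepancies, up to a constant. If a step lost more, then a Euclidean algorithm on a ruled surface (Section \ref{sec:descent}) and Koll\'ar's torsion-freeness theorem would produce many independent adjoint sections (Section \ref{sec:one}). On a germ, the number of such sections is bounded by a colength. On a Fano fibre, it is bounded by a degree.

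Eliminating one variable at a time is familiar from the analytic study of lc thresholds, for example in \cite{PhS00}. The lifting of sections follows the proof of the Koll\'ar--Shokurov connectedness theorem. The reduction to bounded Fano fibres through Mori fibre spaces is standard; see \cite{Bi23,OA26b}.

\section{Preliminaries}

Our terminology for pairs and generalized pairs (g-pairs) is that of \cite{KM98} and \cite[\S2]{Ch24}. Boundaries have real coefficients unless we say otherwise.

\subsection{Divisors and valuations}
For a prime divisor $D$ over $X$, we write $\mu_D$ for the order along $D$ and $a(D,X,B)$ for the log discrepancy. We say that $D$ is \emph{over $X/Z\ni z$} if it is mapped to $z$. The ideal of $z$ is denoted by $\m_z$.

Let $\C\subset K\subset\C(X)$ be a subfield on which $\mu_D$ is not trivial. By Abhyankar's inequality,
$$\mu_D|_K=r_K(D)\,\mu_P$$
for a prime divisor $P$ on a model of $K$ and a positive integer $r_K(D)$. If $\C(X)$ is finite over $K$, then $r_K(D)\leq[\C(X):K]$.

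If $m(K_X+B)\sim0$, there is a rational $m$-canonical form $\omega$ with $\Div_X\omega=-mB$. The \emph{crepant transform} of $B$ on another normal model $W$ of $\C(X)$ is $-\frac1m\Div_W\omega$. The two sub-pairs give the same log discrepancy to any divisor that has a centre on both models.

If $\mld(X/Z\ni z,B)\geq0$, then $(X,B)$ is lc over a neighbourhood of $z$. For $0\leq t\leq1$, there is an effective Cartier divisor $H\ni z$ with $(X,B+tf^*H)$ lc over $z$ as soon as
\begin{equation}\label{eq:goal}
a(D,X,B)\geq t\,\mu_D\m_z\quad\text{for all $D$ over $X/Z\ni z$};
\end{equation}
see \cite[Lemma 2.17 and Corollary 2.19]{Ch24}. We prove our theorems in the form \eqref{eq:goal}.

\subsection{Torsion-freeness}
A \emph{divisorial ring} is the local ring of a smooth variety at the generic point of a prime divisor. Integral schemes of finite type over such a ring are localizations of varieties. So resolutions, canonical divisors, log discrepancies and the next theorem are available for them.

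\begin{thm}[\cite{Ko86}, {\cite[Theorem 6.3]{Fu11}}]\label{thm:tf}
Let $W\to Y$ be a projective surjective morphism from a smooth variety to an affine variety. Let $\Theta$ be a $\Q$-divisor on $W$ with simple normal crossing (snc) support such that $K_W+\Theta\sim_\Q0$. Then $H^1(W,\OO_W(-\lfloor\Theta\rfloor))$ is a torsion-free $\OO(Y)$-module. In particular, it is zero if $W\to Y$ is birational.
\end{thm}

The cited results apply because $-\lfloor\Theta\rfloor\sim_\Q K_W+\{\Theta\}$. For a prime divisor $D$ on $W$ and a rational function $\tau$, note that
\begin{equation}\label{eq:floor}
\mu_D\tau\geq\mu_D\lfloor\Theta\rfloor\iff a(D,W,\Theta)+\mu_D\tau>0.
\end{equation}

\subsection{Fano type fibrations}
Being of Fano type over $Z$ is preserved by birational contractions and by contractions over $Z$ \cite[Lemma 2.8]{PS09}. We use the following consequence of \cite[Theorem 1.1]{Bi21}.

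\begin{thm}\label{thm:bab}
For each $r$ there is a natural number $v_r$ such that every terminal Fano variety $F$ of dimension $r$ has a very ample multiple of $-K_F$ of degree at most $v_r$.
\end{thm}

The same then holds over every field of characteristic zero, by base change.

Let $X\to T$ be a contraction of varieties projective over $Z$, and let $(X,B)$ be klt with $B$ rational and $K_X+B\sim_\Q0$. The canonical bundle formula \cite{Ka98,Am04} gives a klt g-pair $(T,B_T+\bM)$, with $\bM$ b-nef over $Z$ and $K_T+B_T+\bM_T\sim_\Q0$, such that
\begin{equation}\label{eq:cbf}
a(P,T,B_T+\bM)=\min_D\frac{a(D,X,B)}{r_{\C(T)}(D)}.
\end{equation}
Here $P$ is any prime divisor over $T$, and $D$ runs over the divisors such that $\mu_D|_{\C(T)}$ is a positive multiple of $\mu_P$.

\begin{lem}\label{lem:approx}
Let $X$ be of Fano type over an affine variety $Z$. Let $(X,B+\bM)$ be an lc g-pair over $Z$ with $-(K_X+B+\bM_X)$ nef over $Z$. Fix a prime divisor $D_0$ over $X$ and $\eta\in(0,1)$. Then there is a klt pair $(X,\Delta)$, with $\Delta$ rational and $K_X+\Delta\sim_\Q0$, such that
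\begin{align*}
a(D,X,\Delta)&\geq(1-\eta)\,a(D,X,B+\bM)\quad\text{for all }D,\\
a(D_0,X,\Delta)&\leq a(D_0,X,B+\bM)+\eta.
\end{align*}
\end{lem}

\begin{proof}
Choose a klt pair $(X,C)$ with $-(K_X+C)$ ample. Take a log resolution $X'$ on which $\bM$ descends, and let $K_{X'}+B'+\bM_{X'}$ and $K_{X'}+C'$ be the two pullbacks. For small $\theta>0$ put $\Theta=(1-\theta)B'+\theta C'$. Its coefficients are less than one, and $-(K_{X'}+\Theta)$ is nef and big over $Z$.

By Kodaira's lemma, after blowing up further we can raise the coefficients of $\Theta$ by arbitrarily small amounts to get an snc $\Q$-divisor $\Theta'$ with $-(K_{X'}+\Theta')$ ample. Let $\Delta'=\Theta'+\frac1kG$, where $k$ is large and divisible and $G\in|-k(K_{X'}+\Theta')|$ is general. We may arrange that
$$(1-\theta)\,a(D,X',\Theta)\leq a(D,X',\Delta')\leq a(D,X',\Theta)$$
for all prime divisors $D$ on $X'$. As the supports are snc, the same holds for all $D$ over $X'$. The pushdown $\Delta$ of $\Delta'$ is effective, and it has the required properties when $\theta$ is small.
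\end{proof}

Our bounds $t$ are continuous in $\epsilon$. Fixing $D_0$ and letting $\eta\to0$, we see that it suffices to prove \eqref{eq:goal} for klt pairs with rational boundary and $K_X+B\sim_\Q0$.

\section{Descent along blow-ups of points}\label{sec:descent}

Let $S$ be a regular two-dimensional scheme and let $C$ be an effective divisor on $S$ with snc support. Consider a finite sequence of blow-ups of closed points, each lying on the total transform of $C$. Let $\mathcal E$ be the set of components of the last total transform, and let $N(E)$ be the coefficient of $E\in\mathcal E$ in it.

Suppose that $E$ arises by blowing up the point $p$. The \emph{parents} of $E$ are the components through $p$ of the total transform at that stage. There are one or two of them. If there is only one, we call $p$ \emph{free}, and we add a formal second parent $E_2$ with $N(E_2)=0$. In both cases the parents $E_1,E_2$ satisfy $N(E)=N(E_1)+N(E_2)$.

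\begin{lem}\label{lem:descent}
Let $0<\epsilon\leq1$ and $t,\rho>0$. Let $\alpha:\mathcal E\to(0,+\infty]$ be a function, and set $\alpha=1$ on formal parents. Suppose that
\begin{enumerate}
\item $\alpha(E)\geq\max\{\epsilon,tN(E)\}$ for all $E\in\mathcal E$,
\item $\alpha(E_0)=tN(E_0)$ for some $E_0\in\mathcal E$, and
\item $\alpha(E_1)+\alpha(E_2)\leq\alpha(E)+\rho/N(E)$ whenever $E$ has parents $E_1,E_2$.
\end{enumerate}
Then $t\geq\epsilon^2/(3\rho)$, or some coefficient of $C$ is greater than $2\rho$.
\end{lem}

\begin{proof}
Assume that $t<\epsilon^2/(3\rho)$. Put
$$\nu(E)=\frac{\epsilon N(E)}{\rho},\qquad \delta(E)=\frac{\alpha(E)-tN(E)}{\epsilon}\geq0.$$
For every $E$, formal parents included, we have
\begin{equation}\label{eq:basic}
1\leq\frac{\alpha(E)}{\epsilon}\leq\frac{\nu(E)}3+\delta(E).
\end{equation}
Call $E$ \emph{good} if $\nu(E)>2$ and $\delta(E)\leq1/(3\nu(E))$. By \eqref{eq:basic}, $E_0$ is good.

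Let $E$ be good with parents $E_1,E_2$. Write $\nu=\nu(E)$, $\nu_i=\nu(E_i)$ and $\delta_i=\delta(E_i)$. Then $\nu=\nu_1+\nu_2$, and (3) gives
$$\delta_1+\delta_2\leq\delta(E)+\frac1\nu\leq\frac4{3\nu}.$$
Adding \eqref{eq:basic} for $E_1$ and $E_2$, we get $\nu+4/\nu\geq6$. Since $\nu>2$, this forces $\nu>5$. Thus $\delta_i<4/15$, and \eqref{eq:basic} gives $\nu_i>2$ for $i=1,2$. In particular neither parent is formal. Finally,
$$\delta_1+\delta_2\leq\frac4{3(\nu_1+\nu_2)}\leq\frac1{3\nu_1}+\frac1{3\nu_2},$$
so one of the parents is good.

Repeating this step, we reach a good component $E$ of $C$. It has $N(E)>2\rho/\epsilon\geq2\rho$.
\end{proof}

\section{Eliminating one variable}\label{sec:one}

In this section we fix the following data.
\begin{itemize}
\item $\OO$ is a divisorial ring with uniformizer $s$, fraction field $K$ and residue field $\kappa$.
\item $W$ is a regular integral scheme, flat over $\OO$, with a projective surjective morphism to an affine integral $\OO$-scheme $Y$ of finite type.
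\item $\Gamma$ is a $\Q$-divisor on $W$ with $K_W+\Gamma\sim_\Q0$. We write $a(D)=a(D,W,\Gamma)$.
\item $x\in\C(W)$ is transcendental over $K$.
\end{itemize}
A prime divisor $D$ over $W$ is \emph{vertical} if $\mu_Ds>0$, and \emph{horizontal} otherwise. We assume that $a(D)>0$ for all horizontal $D$. We identify $K(x)$ with the function field of $\PP^1_\OO$. Every $D$ over $W$ has a centre on $\PP^1_\OO$ and on each of its blow-ups.

\begin{prop}\label{prop:one}
Let $0<\epsilon\leq1$, and suppose that $a(D)\geq\epsilon\,r_{K(x)}(D)$ for every vertical $D$. Let $R\geq1$ and $b$ be integers. Then at least one of the following holds.
\begin{enumerate}
\item Every vertical $D$ satisfies $a(D)\geq\dfrac{\epsilon^2}{6R}\,\mu_Ds$.
\item There are a vertical $D_0$ and $\tau_0,\dots,\tau_R\in\C(W)^*$ such that
\begin{enumerate}
\item $a(D)+\mu_D\tau_i>(b-1)\mu_Ds$ for every prime divisor $D$ on $W$ whose centre on $\PP^1_\OO$ is not a closed point,
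\item $\mu_{D_0}(\sum c_i\tau_i)=\min_i\mu_{D_0}(c_i\tau_i)$ for all $c_0,\dots,c_R\in K$, and
\item $(b-1)\mu_{D_0}s\leq a(D_0)+\mu_{D_0}\tau_i<b\,\mu_{D_0}s$.
\end{enumerate}
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that vertical divisors exist. We suppose that (2) fails and prove (1).

\emph{Step 1. Thresholds.} Let $t$ be the infimum of $a(D)/\mu_Ds$ over all vertical $D$. For a prime divisor $E$ over the special fibre of $\PP^1_\OO$, put $N(E)=\mu_Es$ and
$$\alpha(E)=\inf\Big\{\frac{a(D)}{r}\;\Big|\;\text{$D$ over $W$},\ \mu_D|_{K(x)}=r\mu_E,\ r>0\Big\}\in(0,+\infty].$$
Horizontal log discrepancies are positive, so both infima can be computed on a log resolution. Hence $t$ is attained, and so is $\alpha(E)$ when it is finite. We have $\alpha(E)\geq\max\{\epsilon,tN(E)\}$ for all $E$. Restricting a divisor that computes $t$ to $K(x)$, we find $E_0$ with $\alpha(E_0)=tN(E_0)$. In particular $t>0$.

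The divisor $E_0$ is extracted from $\PP^1_\OO$ by blowing up its centre finitely many times \cite[Lemma 2.45]{KM98}. Choose $E_0$ so that the number of blow-ups is minimal. If this number is zero, then $N(E_0)=1$ and $t\geq\epsilon$, which gives (1). So we assume that it is positive.

\emph{Step 2. Lifting monomials.} Let $S\to\PP^1_\OO$ be a composite of blow-ups of closed points, and let $p\in S$ be a closed point. Let $E_i$ be the components of the special fibre through $p$, where $i=1$ or $i\in\{1,2\}$. Let $y_i$ be a local equation of $E_i$, and put $N_i=N(E_i)$. Fix a vertical $D_0$ with centre $p$ on $S$. For a monomial $h=\prod y_i^{k_i}$ with $k_i\in\Z$, put
$$\lambda=\lambda(h)=\frac{a(D_0)+\mu_{D_0}h}{\mu_{D_0}s}.$$
We call $h$ \emph{admissible} if
\begin{equation}\label{eq:adm}
b-1\leq\lambda<b\qquad\text{and}\qquad\alpha(E_i)+k_i>\lambda N_i\ \text{ for each }i.
\end{equation}
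We claim that for admissible $h$ there is $\tau\in\C(W)$ that satisfies (a) and
\begin{equation}\label{eq:close}
\mu_{D_0}(\tau-h)>\mu_{D_0}h.
\end{equation}

To see this, replace $W$ by a higher model and $\Gamma$ by its crepant transform. We may then assume that $D_0$ lies on $W$, that there is a morphism $\psi:W\to S$, and that $\Theta=\Gamma+\lambda\Div s$ has snc support. Put $L=-\lfloor\Theta\rfloor$. By \eqref{eq:floor}, a function $\tau$ is a section of $\OO_W(L)$ at the generic point of $D$ if and only if
\begin{equation}\label{eq:section}
a(D)+\mu_D\tau>\lambda\,\mu_Ds.
\end{equation}

Choose an open neighbourhood $S^\circ$ of $p$ on which $\Div y_i=E_i$ and the special fibre is supported on the $E_i$. Shrink it so that no vertical divisor of $W$ is mapped to a closed point of $S^\circ\setminus\{p\}$. Let $D$ be a prime divisor of $\psi^{-1}S^\circ$ that is not mapped to $p$. If $D$ is horizontal, then $\mu_Dh=\mu_Ds=0$ and $a(D)>0$. Otherwise $\mu_D|_{K(x)}=r\mu_{E_i}$ for some $i$ and $r>0$, and
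$$a(D)+\mu_Dh\geq r(\alpha(E_i)+k_i)>r\lambda N_i=\lambda\,\mu_Ds.$$
In both cases $h$ satisfies \eqref{eq:section}.

Thus $h$ is a section of $\OO_W(L+G)$ on $\psi^{-1}S^\circ$, for an effective divisor $G$ supported in $\psi^{-1}(p)$. It therefore defines a global section of $\OO_G(L+G)$, which is killed by a power of $s$. By Theorem \ref{thm:tf}, the image of this section in $H^1(W,\OO_W(L))$ is zero. So there is $\tau\in H^0(W,\OO_W(L+G))$ such that $\tau-h$ is a section of $\OO_W(L)$ on $\psi^{-1}S^\circ$.

Now \eqref{eq:section} for $\tau-h$ at $D_0$ is exactly \eqref{eq:close}. The divisors in (a) are not components of $G$, so (a) follows from \eqref{eq:section} and $\lambda\geq b-1$. This proves the claim.

By \eqref{eq:close}, $\tau$ also satisfies (c). Moreover, if a set of admissible monomials has property (b), then so do their lifts. Since (2) fails, we conclude:
\begin{equation}\label{eq:count}
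\text{a set of admissible monomials with property (b) has at most $R$ elements.}
\end{equation}

\emph{Step 3. The last free point.} In the sequence of blow-ups extracting $E_0$, the first point is free. Let $p$ be the last free point, let $F$ be the component of the special fibre through $p$, and put $g=N(F)$. We show that $g\leq R$.

By the minimality of $E_0$, we have $\alpha(F)>tg$. Apply Step 2 at $p$, with $D_0$ computing $\alpha(E_0)$. Since $\mu_{D_0}s=g\,\mu_{D_0}y_1$, we have $\lambda(y_1^k)=t+k/g$. The second condition in \eqref{eq:adm} reads $\alpha(F)>tg$, which holds. The first holds for $g$ consecutive integers $k$. The corresponding monomials have distinct values modulo $\mu_{D_0}(K^*)$, so they have property (b). Hence $g\leq R$ by \eqref{eq:count}.

\emph{Step 4. The later points.} Let $F'$ be the exceptional curve over $p$. Then $N(F')=g$. All later points of the sequence lie over $F\cap F'$ and are not free. Let $E$ arise from such a point, and write $N=N(E)=N_1+N_2$, where $N_i=N(E_i)$ for the parents $E_1,E_2$. By induction, $\gcd(N_1,N_2)=g$. We show that
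\begin{equation}\label{eq:parents}
\alpha(E_1)+\alpha(E_2)\leq\alpha(E)+\frac{2R}N.
\end{equation}

We may assume that $\alpha(E)$ is finite. Apply Step 2 at the point $E_1\cap E_2$, with $D_0$ computing $\alpha(E)$. For $h=y_1^{k_1}y_2^{k_2}$ put $k=k_1+k_2$ and $l=Nk_1-N_1k$. Then $\lambda(h)=(\alpha(E)+k)/N$. So $h$ is admissible if and only if $k$ lies in a fixed set of $N$ consecutive integers and
$$N_1\alpha(E)-N\alpha(E_1)<l<N\alpha(E_2)-N_2\alpha(E).$$
This interval has length $\ell=N(\alpha(E_1)+\alpha(E_2)-\alpha(E))$, which we may assume to be positive. It contains at least $\ell/g-1$ multiples of $g$. Each multiple of $g$ equals $Nk_1-N_1k$ for exactly $g$ pairs $(k_1,k)$ with $k$ in the given set. Hence there are at least $\ell-g$ admissible monomials, and infinitely many if $\ell=+\infty$.

These monomials have property (b). Indeed, those with different $k$ have distinct values modulo $\mu_{D_0}(K^*)$. Those with the same $k$ differ by powers of $y_1/y_2$, whose residue on $E$ is transcendental over $\kappa$. So \eqref{eq:count} gives $\ell\leq R+g\leq2R$, which is \eqref{eq:parents}.

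\emph{Step 5.} Apply Lemma \ref{lem:descent} near $F\cap F'$, with $C=gF+gF'$ and $\rho=2R$. The coefficients of $C$ are at most $R$, so $t\geq\epsilon^2/(6R)$.
\end{proof}

\section{Proof of Theorem \ref{thm:germ}}

We apply Proposition \ref{prop:one} to general linear projections of the germ, and rule out its second alternative by a length computation.

\begin{proof}[Proof of Theorem \ref{thm:germ}]
\emph{Step 1. Setup.} The case $n=1$ is clear, so let $n\geq2$. By Lemma \ref{lem:approx} we may assume that $Z$ is affine, that $(Z,\Delta)$ is klt, and that $\Div\omega=-m\Delta$ for a rational $m$-canonical form $\omega$. In particular $Z$ is Cohen--Macaulay. Write $\m=\m_z$ and $a(D)=a(D,Z,\Delta)$.

Let $V\to Z$ be a log resolution of $(Z,\Delta)$ and $\m$. Let $\Delta_V$ be the crepant transform of $\Delta$, and write $\m\OO_V=\OO_V(-F)$. Let $x_1,\dots,x_n$ be general linear combinations of generators of $\m$. Then $\Div_Vx_i=F+H_i$, where the $H_i$ are smooth and form an snc divisor together with $\Delta_V$ and the exceptional divisors.

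The $x_i$ generate a reduction of $\m$ at $z$, so $\OO_{Z,z}/(x_1,\dots,x_n)$ has length $e$. After shrinking $Z$, the map $(x_1,\dots,x_n):Z\to\A^n$ is quasi-finite and flat, and $z$ is the only point over the origin. For $1\leq j\leq n$ put
$$K_j=\C(x_1,\dots,x_j),\qquad Z_j=(x_1=\dots=x_j=0),\qquad V_j=H_1\cap\dots\cap H_j.$$
If $j<n$, then $V_j\to Z_j$ is birational, and $Z_j$ is Cohen--Macaulay and generically smooth, hence reduced. Counting monomials of degree less than $j$ in $x_{j+1},\dots,x_n$, we get
\begin{equation}\label{eq:length}
\dim_\C\OO(Z_j)/\m^j\OO(Z_j)\leq e\binom{n-1}{n-j}\leq R_j:=e\,n^{n-j}.
\end{equation}

Put $\epsilon_n=\epsilon/e$ and $\epsilon_j=\epsilon_{j+1}^2/(6R_j)$. We prove by descending induction on $j$ that
\begin{equation}\label{eq:ind}
a(D)\geq\epsilon_j\,r_{K_j}(D)\quad\text{for every $D$ with centre $z$}.
\end{equation}
The analytic local ring of $Z$ at $z$ is a domain, free of rank $e$ over $\C\{x_1,\dots,x_n\}$, and $\mu_D$ is a valuation on it. Hence $r_{K_n}(D)\leq e$, which gives \eqref{eq:ind} for $j=n$.

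\emph{Step 2. Base change.} Let $1\leq j<n$, and assume \eqref{eq:ind} for $j+1$. Fix a prime divisor $P$ over $\A^j$ whose centre is the origin. Let $\OO\subset K_j$ be its local ring, with uniformizer $s$ and residue field $\kappa$, and put $b=a(P,\A^j,0)\geq1$. Let
$$Y=Z\times_{\A^j}\Spec\OO.$$
This affine scheme is flat over $\OO$. Its generic fibre is a localization of $Z$, and its special fibre $Y_0=Z_j\otimes_\C\kappa$ is reduced. So $Y$ is normal and integral, with function field $\C(Z)$. The vertical divisors over $Y$ are exactly the divisors $D$ over $Z$ such that $\mu_D|_{K_j}$ is a positive multiple of $\mu_P$. For them $r_{K_j}(D)=\mu_Ds$.

Along the fibre over the origin, $V\setminus F\to\A^j$ is smooth and $\Supp\Delta_V$ is relatively snc. Let $V'$ be the base change of $V\setminus F$ to $\OO$, with special fibre $V'_0$, and let $\Delta_{V'}$ be the pullback of $\Delta_V$. Near $V'_0$ the crepant transform of $\Delta$ is $\Delta_{V'}-(b-1)V'_0$, and $(V',\Delta_{V'}+V'_0)$ is a log smooth lc sub-pair. Therefore
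\begin{equation}\label{eq:away}
a(D)\geq b\,\mu_Ds\quad\text{for every vertical $D$ whose centre on $Z$ is not $z$},
\end{equation}
and the components of $Y_0$ have $a(D)=b$ and $\mu_Ds=1$. The horizontal prime divisors on $Y$ are prime divisors on $Z$, so they have $a(D)\leq1$.

Let $W\to Y$ be a resolution, and let $\Gamma$ be the crepant transform of $\Delta$ on $W$. Take $x=x_{j+1}$. Every vertical $D$ satisfies $a(D)\geq\epsilon_{j+1}r_{K_{j+1}}(D)$. This is the induction hypothesis if $D$ has centre $z$. Otherwise it follows from \eqref{eq:away}, since $\mu_Ds\geq r_{K_{j+1}}(D)$.

So Proposition \ref{prop:one} applies with $\epsilon_{j+1}$, $R=R_j$ and this $b$. If its first alternative holds for every $P$, we get \eqref{eq:ind} for $j$. Suppose instead that there are $D_0$ and $\tau_0,\dots,\tau_R$ as in the second alternative. Define an ideal
$$I=\{\tau\in\OO(Y)\mid a(D_0)+\mu_{D_0}\tau\geq b\,\mu_{D_0}s\}.$$

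\emph{Step 3. The module $\OO(Y)/I$ contains $\kappa^{R+1}$.} The map $x_{j+1}:Z_j\to\A^1$ is flat, so no component of $Y_0$ is mapped to a closed point of $\PP^1_\OO$. Hence (a) applies to every prime divisor $D$ on $Y$. With the values of $a(D)$ found in Step 2, it gives $\mu_D\tau_i>-1$. Thus $\tau_i\in\OO(Y)$.

By (c), $s\tau_i\in I$. By (b) and (c), a combination $\sum c_i\tau_i$ with $c_i\in\OO$ lies in $I$ only if every $c_i$ lies in $s\OO$. So the $\tau_i$ generate an $\OO$-submodule of $\OO(Y)/I$ isomorphic to $\kappa^{R+1}$.

\emph{Step 4. The module $\OO(Y)/I$ is generated by $R$ elements over $\OO$.} We first show that the image of $I$ in $\OO(Y_0)$ contains $\m^j\OO(Y_0)$. Blowing up further, we may assume that $D_0$ lies on $W$, that the birational transform $S$ of $Y_0$ is regular, and that
$$\Theta:=\Gamma+b\Div s=S+\Theta_1$$
has snc support. Here $S$ and $\Theta_1$ have no common component. By Theorem \ref{thm:tf} we have $H^1(W,\OO_W(-\lfloor\Theta\rfloor))=0$. So the restriction map
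$$H^0(W,\OO_W(-\lfloor\Theta_1\rfloor))\longrightarrow H^0(S,\OO_S(-\lfloor\Theta_1|_S\rfloor))$$
is surjective. Its source lies in $\OO(Y)$, because the pushdown of $\Theta_1$ to $Y$ is effective. It lies in $I$ by \eqref{eq:floor}; if $D_0$ were a component of $S$, this would be trivial. It remains to see that every $\varphi\in\m^j$ defines an element of the target.

The form $s^{-bm}\omega$ has divisor $-m\Theta$ on $W$, so its residue on $S$ has divisor $-m\Theta_1|_S$. The form $(x_1\cdots x_j)^{-m}\omega$ has divisor $-m(\Delta_V+jF+H_1+\dots+H_j)$ on $V$, so its residue on $V_j$ has divisor $-m(\Delta_V+jF)|_{V_j}$. Up to a nonzero factor coming from $P$, both residues are the restriction to the fibre of the relative form $\omega/(dx_1\wedge\dots\wedge dx_j)^{m}$. Hence $(S,\Theta_1|_S)$ is crepant birational to
$$\big(V_j,(\Delta_V+jF)|_{V_j}\big)\otimes_\C\kappa.$$

Now $(V_j,\Delta_V|_{V_j})$ is a klt sub-pair, and $\varphi$ vanishes along $jF$. So $(S,\Theta_1|_S-\Div\varphi)$ is a klt sub-pair on each component of $S$ where $\varphi\neq0$. This gives $\Div\varphi\geq\lfloor\Theta_1|_S\rfloor$, as required.

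By \eqref{eq:length}, $\OO(Y)/(I+s\OO(Y))$ has dimension at most $R$ over $\kappa$. Since $I$ contains a power of $s$, the $\OO$-module $\OO(Y)/I$ is generated by $R$ elements.

\emph{Step 5.} Over a discrete valuation ring, every submodule of a module with $R$ generators has $R$ generators. So Steps 3 and 4 contradict each other, and \eqref{eq:ind} holds for all $j$.

For $j=1$ we have $r_{K_1}(D)=\mu_Dx_1\geq\mu_D\m$. Thus \eqref{eq:goal} holds with
$$\epsilon_1=\Big(\frac\epsilon e\prod_{i=1}^{n-1}(6en^i)^{-2^{-i}}\Big)^{2^{n-1}}\geq\Big(\frac{\epsilon}{6n^2e^2}\Big)^{2^{n-1}},$$
where we used $\sum2^{-i}\leq1$ and $\sum i2^{-i}\leq2$.
\end{proof}

\section{The surface case}

As in \cite[\S7]{Ch24}, we work with the fundamental cycle. Lemma \ref{lem:descent} can be applied to it directly, with no projection.

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The germ $Z\ni z$ is klt \cite[Lemma 7.4]{Ch24}, hence rational. Let $W\to Z$ be the minimal resolution of $z$, or the blow-up of $z$ if $z$ is a smooth point. By \cite{Ar66}, $\m_z\OO_W=\OO_W(-C)$ for the fundamental cycle $C$. Its support is the snc exceptional divisor, $-C$ is nef over $Z$, and $(K_W+C)\cdot C=-2$.

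Write the pullback of $K_Z+\Delta$ as $K_W+\Delta'+G$, where $\Delta'$ is the birational transform of $\Delta$. The coefficients of $G$ are less than one, so $C-G\geq0$. Hence
$$\Delta'\cdot C=-(K_W+C)\cdot C+(C-G)\cdot C\leq2.$$

Let $t$ be the lc threshold of $\m_z$ with respect to $(Z,\Delta)$. It is computed by a divisor $E_0$ over $z$, so $t>0$. Extract $E_0$ from $W$ by blowing up points, and put $\alpha(E)=a(E,Z,\Delta)$ and $N(E)=\mu_E\m_z$. Let $E$ arise from a point $p$, with parents $E_1,E_2$, and let $\Delta''$ be the birational transform of $\Delta$ at that stage. Then
$$\alpha(E_1)+\alpha(E_2)-\alpha(E)=\mult_p\Delta''.$$
The total transform of $C$ has multiplicity $N(E)$ at $p$, so the projection formula gives $N(E)\mult_p\Delta''\leq\Delta'\cdot C\leq2$. By Lemma \ref{lem:descent} with $\rho=2$, either $t\geq\epsilon^2/6$ or $C$ has a coefficient greater than $4$.

In the second case $Z\ni z$ is the $E_8$ singularity. Indeed, $C$ is reduced unless the dual graph has a fork at a $(-2)$-curve. Among those graphs, the computation in \cite[Appendix A]{Ch24} shows that only $E_8$ has a coefficient greater than $4$.

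So let $Z\ni z$ be the $E_8$ singularity, and let $Y\to Z$ extract only the fork curve $E$. Then $\mu_E\m_z=6$, and the different on $E\cong\PP^1$ has coefficients $\frac12,\frac23,\frac45$. Choose a Cartier divisor $H\ni z$ with $\mu_EH=6$. Put $a=a(E,Z,\Delta)\geq\epsilon$ and $\Omega=\Delta+\frac a6H$, so that $a(E,Z,\Omega)=0$. The birational transform $\Omega_Y$ of $\Omega$ has degree
$$2-\tfrac12-\tfrac23-\tfrac45=\tfrac1{30}$$
on $E$. So adjunction for $(Y,E+\Omega_Y)$ gives a boundary on $E$ whose coefficients are at most $\frac45+\frac1{30}<1$. By inversion of adjunction \cite[Theorem 5.50]{KM98}, $(Y,E+\Omega_Y)$ is plt near $E$. Hence $t=a/6\geq\epsilon^2/6$. For $\Delta=0$ we have $\mld(Z\ni z,0)=a=1$ and $t=1/6$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

It remains to descend from $X$ to $Z$. We first treat one fibration with terminal Fano fibres.

\begin{prop}\label{prop:fibre}
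Let $X\to T\to Z$ be contractions with $\dim Z>0$, and let $z\in Z$ be a closed point. Suppose that
\begin{itemize}
\item the generic fibre $F$ of $X\to T$ is a terminal Fano variety of dimension $r\geq1$,
\item $(X,B)$ is klt, $B$ is rational and $K_X+B\sim_\Q0$, and
\item $\mld(X/Z\ni z,B)\geq\epsilon$, where $0<\epsilon\leq1$.
\end{itemize}
Put $\gamma_r=1/(6\cdot2^rv_r^2)$. Then every $D$ over $X/Z\ni z$ satisfies
$$a(D,X,B)\geq(\gamma_r\epsilon)^{2^r}\,r_{\C(T)}(D).$$
\end{prop}

\begin{proof}
Write $a(D)=a(D,X,B)$, $v=v_r$ and $K_0=\C(T)$. By Theorem \ref{thm:bab}, $F$ has a very ample divisor $A$ with $A^r\leq v$. Take general sections $\sigma_0,\dots,\sigma_r\in H^0(F,\OO_F(A))$, and put $x_i=\sigma_i/\sigma_0$ and $K_j=K_0(x_1,\dots,x_j)$. Let
$$R=2^rv,\qquad\epsilon_r=\epsilon/v,\qquad\epsilon_j=\epsilon_{j+1}^2/(6R).$$
We show by descending induction on $j$ that $a(D)\geq\epsilon_jr_{K_j}(D)$ for all $D$ over $X/Z\ni z$. This suffices, because $\epsilon_0\geq(\epsilon_r/(6R))^{2^r}=(\gamma_r\epsilon)^{2^r}$. The case $j=r$ holds since $[\C(X):K_r]=A^r\leq v$.

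Let $0\leq j<r$, and let $F_j\subset F\otimes_{K_0}K_j$ be defined by $\sigma_i=x_i\sigma_0$ for $1\leq i\leq j$. It is a complete intersection in a Cohen--Macaulay scheme. The open set $\sigma_0\neq0$ of $F_j$ is a localization of $X$. Its complement is a Cartier divisor $A_j$, namely the base change of
$$(\sigma_0=\dots=\sigma_j=0)\subset F.$$
By Bertini's theorem this locus is reduced of codimension $j+1$, and its generic points are smooth points of $F$ outside $\Supp B$. Thus $F_j$ is normal and integral, with function field $\C(X)$. The components of $A_j$ are the exceptional divisors of the blow-up of that locus, so they have $a(D)=j+1$. All other prime divisors on $F_j$ have $a(D)\leq1$.

It follows that a function $\tau$ with $a(D)+\mu_D\tau>0$ for all prime divisors $D$ on $F_j$ is a section of $\OO_{F_j}(jA_j)$. A reduced projective scheme of pure dimension $k$ and degree at most $v$ has $h^0(\OO(l))\leq v\binom{l+k}{k}$ for $l\geq0$, by induction using general hyperplane sections. Hence
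\begin{equation}\label{eq:h0}
\dim_{K_j}H^0(F_j,\OO_{F_j}(jA_j))\leq v\binom rj\leq R.
\end{equation}

Now fix a divisor over $X/Z\ni z$, and let $\OO\subset K_j$ be the valuation ring of its restriction. It is a divisorial ring that dominates $\OO_{Z,z}$. Let $W$ be a regular integral projective $\OO$-scheme whose generic fibre is a resolution of $F_j$, and let $\Gamma$ be the crepant transform of $B$. Every divisor over $W$ has a centre on $X$, and the vertical ones are over $X/Z\ni z$.

By the induction hypothesis, Proposition \ref{prop:one} applies with $Y=\Spec\OO$, $x=x_{j+1}$, $\epsilon_{j+1}$, $R$ and $b=1$. In its second alternative, the functions $\tau_0,\dots,\tau_R$ would be sections of $\OO_{F_j}(jA_j)$ by (a), and linearly independent over $K_j$ by (b). This contradicts \eqref{eq:h0}. So the first alternative holds, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
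Fix $d$ and the germ $Z\ni z$. Put $\gamma=\min_{1\leq r\leq d}\gamma_r$. Put $\beta=6$ if $n\leq2$, and $\beta=6n^2e^2$ otherwise. For $n\leq k\leq d$ define
$$t_k(\epsilon)=(\gamma^2\epsilon)^{2^{k-1}}\beta^{-2^{n-1}}.$$
We prove by induction on $k=\dim X$ that \eqref{eq:goal} holds with $t=t_k(\epsilon)$. We do so for all g-pairs that satisfy the hypotheses of the theorem. After shrinking $Z$ and applying Lemma \ref{lem:approx}, we may assume that we have a usual klt pair $(X,B)$ with $B$ rational and $K_X+B\sim_\Q0$.

If $k=n$, then $(Z,f_*B)$ is a klt pair crepant to $(X,B)$. The claim is clear for $n=1$. It follows from Theorem \ref{thm:surface} for $n=2$ and from Theorem \ref{thm:germ} for $n\geq3$.

Let $k>n$. Replace $X$ by a small $\Q$-factorialization and then by a $\Q$-factorial terminalization \cite[Corollary 1.4.3]{BCHM}. The crepant pullback of any boundary stays effective, so $X$ is still of Fano type over $Z$. As $-K_X$ is big over $Z$, an MMP on $K_X$ over $Z$ ends with a Mori fibre space. This MMP is crepant for $K_X+B$. So we may assume that there is a contraction $X\to T$ over $Z$ whose generic fibre is a terminal Fano variety of dimension $r\geq1$.

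The variety $T$ is of Fano type over $Z$. By \eqref{eq:cbf} and Proposition \ref{prop:fibre}, the induced g-pair satisfies
$$\mld(T/Z\ni z,B_T+\bM)\geq\epsilon':=(\gamma\epsilon)^{2^r}.$$
Since $\gamma^2\epsilon'\geq(\gamma^2\epsilon)^{2^r}$, we have $t_{k-r}(\epsilon')\geq t_k(\epsilon)$. Let $D$ be a divisor over $X/Z\ni z$, and write $\mu_D|_{\C(T)}=l\mu_P$. By \eqref{eq:cbf} and the induction hypothesis,
$$a(D,X,B)\geq l\,a(P,T,B_T+\bM)\geq l\,t_k(\epsilon)\,\mu_P\m_z=t_k(\epsilon)\,\mu_D\m_z.$$
This completes the induction. The theorem follows with $c_d=\big(\gamma^2/(6d^2)\big)^{2^{d-1}}$.
\end{proof}

\end{document}
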